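\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\newtheorem*{The*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newtheorem*{Rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\XX}{\mathbb X}
\newcommand{\LL}{\mathbb L}
\newcommand{\hG}{\widehat G}
\newcommand{\hB}{\widehat B}
\newcommand{\hT}{\widehat T}
\newcommand{\hP}{\widehat P}
\newcommand{\hM}{\widehat M}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hp}{\widehat{\mathfrak p}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tN}{\widetilde{\mathcal N}}
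\newcommand{\alc}{\mathbf a}
\newcommand{\calc}{\overline{\mathbf a}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\ngt}{neg}

\title[Unipotent $\ell$-blocks and weight polytopes]{Unipotent $\ell$-blocks of $p$-adic groups and weight polytopes on the stack of Langlands parameters}
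\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an unramified reductive group over a non-archimedean local field $F$. Zhu has embedded the derived category of unipotent representations of $G(F)$, over $\Ql$ or over $\Fl$ for $\ell$ not too small, into coherent complexes on the stack of Langlands parameters. We determine the image. It consists of the complexes with trivial central character whose syzygies have all their weights in the convex hull of the Weyl orbit of $2\rho$. This describes the product of the unipotent $\ell$-blocks, up to derived equivalence, in terms of the dual group alone. We also show that larger polytopes correspond to the closures of the Newton strata, and that the cuspidal representations are those whose weights avoid the boundary of the polytope.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$, let $G$ be a connected reductive group over $F$, and let $\ell\neq p$ be a prime. The block theory of the smooth representations of $G(F)$ has two parts: to list the blocks, and to say what each of them is as a category.

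The first part has advanced a great deal. After the work of Vign\'eras \cite{Vig} and Helm \cite{Helm} on $\mathrm{GL}_n$, Lanard \cite{Lan} classified the unipotent $\ell$-blocks of simply-connected groups. Reductions of the general problem to depth zero are obtained in \cite{HKSS} and \cite{DF}. Much less is known about the second part. Over $\mathbb C$, a unipotent block is the module category of an affine Hecke algebra. Modulo $\ell$, one block can gather many Bernstein components, as \cite{Lan} shows for $\mathrm{Sp}_{2n}$, and it can contain new cuspidal representations which no affine Hecke algebra attached to these components detects.

\bigskip

The categorical Langlands program suggests where to look for a description. Hellmann \cite{Hel}, Ben-Zvi--Chen--Helm--Nadler \cite{BCHN} and Zhu predicted that the derived category of $G(F)$ embeds into coherent complexes on the stack of Langlands parameters. From now on, suppose that $G$ is unramified and that the field of coefficients $\Lambda$ satisfies the following condition.
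\begin{equation}\label{star}\tag{$*$}
\parbox{0.85\textwidth}{Either $\Lambda=\Ql$, or $\Lambda=\Fl$ with $\ell$ larger than the Coxeter number of every simple factor of $G$, $\ell\neq19$ if there is a factor $E_7$, and $\ell\neq31$ if there is a factor $E_8$.}
\end{equation}
For unipotent representations, Zhu \cite{Zhu} has constructed such an embedding $\LL$. It is defined on a larger category $\cS$ of sheaves on the stack of $G$-isocrystals. This category is glued from the unipotent representations of all the groups $G_b(F)$, for $b$ in the Kottwitz set $B(G)$. The representations of $G(F)$ thus account for a small part of the coherent complexes. To turn $\LL$ into a description of the blocks, one has to say which part. This is the question that we answer.

\bigskip

Let $\hG$ be the dual group over $\Lambda$, with Frobenius automorphism $\sigma$, Weyl group $W$ and sum of positive roots $2\rho$. The scheme of tame parameters is
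\[ Z=\{(g,\tau)\in A:\ g\sigma(\tau)g^{-1}=\tau^q\},\qquad A=\hG\times\hG .\]
Let $X$ be the open and closed substack of $Z/\hG$ where $\tau$ is unipotent, and $\Coh(X)$ its category of bounded coherent complexes. An object $\cF$ of $\Coh(X)$ is in particular a complex of $\cO(A)$-modules. At a point $z\in Z$ it has finite dimensional spaces of syzygies $\Tor_i^{\cO(A)}(\cF,\Lambda_z)$, on which the stabilizer of $z$ acts.

For a dominant $\sigma$-invariant real weight $\nu$, consider the polytope
\[\Pi(\nu)=\Conv\big(W\cdot(2\rho+\nu)\big).\]
The \emph{window} $\cW(\nu)$ is the full subcategory of those $\cF\in\Coh(X)$ with the following property: for every $z$ and every torus $S$ fixing $z$, the weights of $S$ on the syzygies of $\cF$ at $z$ lie in the image of $\Pi(\nu)$ in $X^*(S)_{\mathbb R}$.

Write $\Rep^1_\Lambda(G(F))$ for the unipotent category. Over $\Fl$, it is the product of the unipotent $\ell$-blocks.

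\begin{The*}
Assume \eqref{star}. The functor $\LL$ is an equivalence from the bounded derived category of finitely generated objects of $\Rep^1_\Lambda(G(F))$ onto the category of objects of $\cW(0)$ on which $Z(\hG)^\sigma$ acts trivially.

The same holds for the inner form $G_b$ attached to a basic $b\in B(G)$, with the window $\cW(\nu_b)$ and the character $\kappa(b)$ of $Z(\hG)^\sigma$.
\end{The*}

Here $\nu_b$ and $\kappa(b)$ are the Newton and Kottwitz points of $b$. The polytope does not depend on $q$ or $\ell$. The order of $q$ modulo $\ell$, which governs the blocks, enters only through the equation of $Z$.

The theorem is the first case of a dictionary between Newton points and weight polytopes.

\begin{The*}
Assume \eqref{star}. For every $\nu$, the functor $\LL$ is an equivalence from the category of objects of $\cS$ supported on $\{b:\nu_b\le\nu\}$ onto $\cW(\nu)$.
\end{The*}

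Cuspidality can be read on the same polytope. A representation is called cuspidal if all its proper Jacquet modules vanish; modulo $\ell$ it need not be supercuspidal.

\begin{The*}
Assume \eqref{star} and let $b$ be basic. A finitely generated object $\pi$ of $\Rep^1_\Lambda(G_b(F))$ is cuspidal if and only if the weights of the syzygies of $\LL(\pi)$ lie in the relative interior of the image of $\Pi(\nu_b)$.
\end{The*}

\bigskip

Let us situate these results. Modulo $\ell$, Yang and Zhu \cite{YZ} proved that $\LL$ is an equivalence at generic parameters, and Sempliner and Yang \cite{SY} proved that certain compactly induced representations are sent to Cohen--Macaulay sheaves. The closest work is that of Bertoloni Meli and Koshikawa \cite{BMK}. They construct on the stack of parameters counterparts of the structures present on $\mathrm{Bun}_G$, including a subcategory which corresponds to the basic locus under the conjectural equivalence of Fargues and Scholze. Our theorems establish identifications of this kind for Zhu's functor, also modulo $\ell$. We do not compare their definition with ours.

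Categories defined by weight polytopes were introduced by \v Spenko and Van den Bergh \cite{SVdB} and by Halpern-Leistner and Sam \cite{HLS}. Our definition is modelled on the quasi-BPS categories of P\u adurariu and Toda \cite{PT1}; see also \cite{BPT}. That such categories should be Langlands dual to semistable loci is part of their Dolbeault conjecture \cite{PT2}.

\bigskip

The proof rests on two estimates for the complexes $\cE_w$ attached to Wakimoto sheaves, for $w$ in the extended affine Weyl group. The first bounds the weights of $\cE_w$ by $2\rho$ plus the displacement $w\sigma(a)-a$ of any point $a$ of the closed fundamental alcove. The inequalities defining the alcove are exactly those which the estimate requires. The second says that $\cE_w$ has no morphisms to a complex whose weights are too small, when $w$ comes from a Levi subgroup. It is a vanishing theorem in the style of \cite{Tel} and \cite{HL}. A folding argument reduces the generators of each Newton stratum to these two situations. Finally, we use the resolutions given by the Bruhat--Tits building to show that every object of a window is reached.

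\begin{Rem*}
The construction of $\LL$ is used as an input; what we need from it is stated in Theorems \ref{thmAut} and \ref{thmSpec}. The condition \eqref{star}, and the restriction to unipotent representations over a field, are inherited from it. We describe derived categories, and do not identify on the side of parameters the $t$-structure whose heart is $\Rep^1_\Lambda(G(F))$.
\end{Rem*}

\tableofcontents

\section{Notations}

Throughout, $G$ is unramified and \eqref{star} holds. We fix a square root of $q$ in $\Lambda$ and a generator of the tame inertia group. Let $\hT\subset\hB\subset\hG$ be part of a $\sigma$-stable pinning. Put $\XX=X^*(\hT)$ and $\XX^\vee=X_*(\hT)$. A \emph{root} always means a root of $\hG$, and the roots of $\hB$ are the negative ones. On the flag variety $\cB=\hG/\hB$, the line bundle $\cO(\mu)$ has fibre $\mu$ at the base point; it is globally generated for dominant $\mu$.

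We write $\eta^+$ for the dominant conjugate of $\eta\in\XX_{\mathbb R}$ and $\le$ for the dominance order. For dominant $\nu$, we have $\eta\in\Conv(W\nu)$ if and only if $\eta^+\le\nu$. A cocharacter $\lambda$ of $\hG$ has a dominant conjugate $\lambda^+\in\XX^\vee$, and we put
\[ n_\lambda=\langle\lambda^+,2\rho\rangle .\]
This is the sum of the positive weights of $\lambda$ on $\hg$.

The extended affine Weyl group of $G$ is $\tW=\XX\rtimes W$. It acts on $\XX_{\mathbb R}$, with $t_\mu$ acting as translation by $\mu$. The \emph{walls} are the hyperplanes $\langle\alpha^\vee,\cdot\rangle=n$ with $n\in\mathbb Z$. The fundamental alcove $\alc$ is defined by $0<\langle\alpha^\vee,\cdot\rangle<1$ for all $\alpha>0$. It is stable under $\sigma$ and under translation by central vectors. The Newton vector $\nu_w$ of $w\in\tW$ is defined by $(w\sigma)^n=t_{n\nu_w}$ for $n$ sufficiently divisible.

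All functors and fibre products are derived. A stable category is \emph{generated} by a family of objects if it is the smallest subcategory containing them and closed under shifts, cones and direct summands. We denote it by $\langle\cdots\rangle$.

If $\cC$ has a bounded $t$-structure, we extend it to $\Ind\cC$ by filtered colimits. An object of $\Ind\cC$ which is bounded below and has zero cohomology is zero. An arbitrary object with zero cohomology is called \emph{negligible}. It lies in $(\Ind\cC)^{\le-n}$ for every $n$, so it has no nonzero morphism to an object that is bounded below.

\section{The unipotent categorical correspondence}

This section recalls the results of \cite{Zhu} that we use, and relates the categories attached to the Newton strata to the unipotent categories of \cite{Lan}.

\subsection{Sheaves on the stack of isocrystals}

Let $\cH$ be the monoidal category of Iwahori-equivariant constructible complexes on the affine flag variety of $G$. It has standard and costandard objects $\Delta_w$ and $\nabla_w$, for $w\in\tW$, and $\Delta_{w^{-1}}$ is the inverse of $\nabla_w$. For $\mu=\mu_1-\mu_2$ with $\mu_1,\mu_2$ dominant, let $\theta_\mu=\nabla_{t_{\mu_1}}*\nabla_{t_{\mu_2}}^{-1}$ be the Wakimoto sheaf. We put
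\[\Theta_w=\nabla_v*\theta_\mu\qquad\text{for } w=vt_\mu,\ v\in W .\]

The stack $\Isoc_G$ has Newton strata indexed by $B(G)$, with inclusions $i_b$. A subset of $B(G)$ is closed if it is stable under passing to smaller elements. Sheaves on the stratum of $b$ are complexes of smooth representations of $G_b(F)$. Among them, let $\cD_b$ be the category generated by the complexes
\[\cind_{\cK}^{G_b(F)}R\Gamma_c(\mathsf X,\Lambda),\]
where $\cK$ is a parahoric subgroup and $\mathsf X$ is a Deligne--Lusztig variety in the flag variety of its reductive quotient. Let $\cS$ be the category denoted by $\mathrm{Shv}^{\mathrm{unip}}_{\mathrm{f.g.}}(\Isoc_G,\Lambda)$ in \cite{Zhu}. An element $w\in\tW$ defines $b_w\in B(G)$, whose Newton point is $\nu_w^+$.

\begin{The}[{\cite[\S\S3--4]{Zhu}}]\label{thmAut}
\leavevmode
\begin{enumerate}
\item For $Y\subseteq B(G)$ closed, the subcategory $\cS_Y$ of objects of $\cS$ supported on $Y$ is generated by the $i_{b!}\cD_b$ with $b\in Y$. It is also generated by the $i_{b*}\cD_b$ with $b\in Y$.
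\item There is an exact functor $\Ch:\cH\to\cS$ with $\Ch(H*H')\simeq\Ch(H'*\sigma H)$. The category $i_{b!}\cD_b$ is generated by the $\Ch(\Delta_w)$, where $w$ has minimal length in its $\sigma$-conjugacy class and $b_w=b$.
\item Let $\omega\in\tW$ have length zero, and $b=b_\omega$. Let $K$ be an $\omega\sigma$-stable set of simple affine reflections generating a finite group $W_K$, and $\cK\subset G_b(F)$ the corresponding parahoric subgroup. Up to shift, the $\Ch(\Delta_{u\omega})$ for $u\in W_K$ are the objects $i_{b*}\cind_\cK^{G_b(F)}R\Gamma_c(\mathsf X,\Lambda)$.
\end{enumerate}
\end{The}

\begin{Def}
An element $w\in\tW$ is \emph{centred} if $w\sigma(a)=a+\nu_w$ for some $a\in\calc$.
\end{Def}

\begin{Cor}\label{corCentred}
The category $i_{b!}\cD_b$ is generated by objects $\Ch(\Delta_w)$ with $w$ centred and $b_w=b$.
\end{Cor}

\begin{proof}
By He and Nie \cite[\S2]{HN1}, any element can be brought to a centred one by moves $w\mapsto sw\sigma(s)$ which do not increase the length. If we start from an element of minimal length, these moves preserve the length. Each of them is then trivial or a cyclic shift of a reduced expression, and leaves $\Ch(\Delta_w)$ unchanged.
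\end{proof}

\subsection{The strata and the unipotent categories}

Fix $b$, and put $\cA_b=\Rep^1_\Lambda(G_b(F))$. This is the category of depth zero representations $V$ such that, for each parahoric subgroup $\cK$ with pro-$p$ radical $\cK^+$, the module $V^{\cK^+}$ lies in the unipotent blocks of $\Lambda[\cK/\cK^+]$. It is a direct factor of the category of smooth representations \cite{Lan0}, and it is locally noetherian \cite{DHKM}. It has a finitely generated projective generator $P_b$, namely the sum of the compact inductions of the unipotent block algebras of the standard parahoric subgroups. Let $\cA_b^{\mathrm{fg}}$ be the subcategory of finitely generated objects.

\begin{Pro}\label{proStrata}
We have $\cD_b=D^b(\cA_b^{\mathrm{fg}})$. For every exact functor $\Phi:\cD_b\to\Coh(X)$, there is an integer $r$ such that $\Phi(\cD_b^{\le0})\subseteq\Coh(X)^{\le r}$ and $\Phi(\cD_b^{\ge0})\subseteq\Coh(X)^{\ge-r}$.
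\end{Pro}

\begin{proof}
Let $\Omega$ be the quotient of $G_b(F)$ by the subgroup generated by the parahoric subgroups. It is a finitely generated abelian group, and by \eqref{star} the order of its torsion subgroup is invertible in $\Lambda$. So the trivial module has a finite resolution by finitely generated projective $\Lambda[\Omega]$-modules.

Let $V\in\cA_b$. We tensor this resolution with the chain complex of the building with coefficients $V^{\cK^+}$, which is a resolution of $V$ by \cite[Thm.~2.4]{MS}. We obtain a resolution of $V$ of length bounded independently of $V$. Its terms are summands of finite sums of the representations $\cind_\cK V^{\cK^+}$.

Let $\Sigma$ be the finite set of representations $\cind_\cK S$, with $\cK$ standard and $S$ a simple module in a unipotent block. Each $\cind_\cK V^{\cK^+}$ is a filtered union of finite extensions of objects of $\Sigma$. Hence, in $\Ind D^b(\cA_b^{\mathrm{fg}})$, every $V$ lies in the subcategory generated by $\Sigma$ under colimits and shifts. By compactness, $\Sigma$ generates $D^b(\cA_b^{\mathrm{fg}})$. The same resolution bounds the degrees of $\Phi(V)$ in terms of those of the finitely many objects of $\Phi(\Sigma)$, for any exact functor $\Phi$ on $D^b(\cA_b^{\mathrm{fg}})$.

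It remains to see that the complexes $R\Gamma_c(\mathsf X,\Lambda)$ generate the bounded derived category of the unipotent blocks of $\cK/\cK^+$. Over $\Ql$ this is the definition of unipotent characters. Over $\Fl$ it follows from \cite[Thm.~1.2]{BDR}, which applies when all elementary abelian $\ell$-subgroups lie in tori. This holds here because $\ell\nmid|W|$.
\end{proof}

\subsection{The coherent side}

The group $\hG$ acts on $A$ by $h\cdot(g,\tau)=(hg\sigma(h)^{-1},h\tau h^{-1})$. The scheme $Z$ is the fibre over $1$ of the equivariant map
\[c:A\to\hG,\qquad c(g,\tau)=g\sigma(\tau)g^{-1}\tau^{-q}.\]
It is a complete intersection, so it is also the derived fibre. Let $i:Z\to A$ be the inclusion.

Let $\tN$ be the variety of pairs $(\tau,B)$ with $B\in\cB$ and $\tau$ in the unipotent radical of $B$. Put
\[\mathbf G=\hG/\hG,\qquad \mathbf U=\tN/\hG,\qquad \mathbf{St}=\mathbf U\times_{\mathbf G}\mathbf U .\]
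Both $\mathbf G$ and $\mathbf U$ carry the endomorphisms $\sigma$ and $[q]:\tau\mapsto\tau^q$. Given two maps $p_0,p_1$ from a stack $\mathbf Y$ to a stack with such endomorphisms, let $\cL\mathbf Y$ be the equalizer of $\sigma p_0$ and $[q]p_1$. For $p_0=p_1=\mathrm{id}$ we get $\cL\mathbf G=Z/\hG$. The two projections of $\mathbf{St}$ give maps
\[\mathbf{St}\xleftarrow{\ \delta\ }\cL\mathbf{St}\xrightarrow{\ \pi\ }X .\]

Let $s\in W$ be a simple reflection. An \emph{$s$-line} is the projective line of Borel subgroups contained in a minimal parabolic subgroup of type $s$. The triples $(\tau,B,B')$, with $(\tau,B)\in\tN$ and $B'$ on the $s$-line through $B$, form a $\mathbb P^1$-bundle over $\tN$. Let $S_s$ be the sum of two divisors in this bundle: the one where $B'=B$, and the one where $\tau$ lies in the unipotent radical of the parabolic subgroup. The stack $S_s/\hG$ is a closed substack of $\mathbf{St}$.

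\begin{The}[{\cite{Bez}, \cite{BR}, \cite[\S5]{Zhu}}]\label{thmSpec}
\leavevmode
\begin{enumerate}
\item There is a monoidal equivalence $\mathbb B:\cH\to\Coh(\mathbf{St})$. It sends $\theta_\mu$ to $\cO(\mu)$ on the diagonal, and $\nabla_s$ to $\cO_{S_s}$ for every simple reflection $s\in W$.
\item There is a fully faithful functor $\LL:\cS\to\Coh(X)$ such that $\LL\circ\Ch\simeq\pi_*\delta^*\circ\mathbb B$ up to shift. Its image contains $V\otimes\cO_X$ for every finite dimensional representation $V$ of $\hG$.
\end{enumerate}
\end{The}

The last assertion combines two facts: $\cO_X$ corresponds to the Gelfand--Graev representation, and the image is stable under the spectral action. They are also recalled in \cite{SY} and \cite{YZ}.

\begin{Rem}
Normalizations vary in the literature. The canonical bundle of $\mathbf U$ is trivial, so using $!$-pullbacks in place of $*$-pullbacks only introduces shifts. Changing the chamber used to define Wakimoto sheaves conjugates $\mathbb B$ by $\nabla_{w_0}$, which does not affect $\Ch$. With the opposite convention for the isocrystal attached to $w$, one must replace $\nu_b$ by $-w_0\nu_b$ and $\kappa(b)$ by $-\kappa(b)$ in our results.
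\end{Rem}

For $w=vt_\mu$, we put $\cE_w=\LL\Ch(\Theta_w)$. Let us make it explicit. Choose a reduced expression $v=s_1\cdots s_k$, and let
\[ S_v=S_{s_1}\times_{\tN}\cdots\times_{\tN}S_{s_k},\]
with $S_1=\tN$. Then $\cL(S_v/\hG)=Y_v/\hG$, where
\[ Y_v=(\hG\times S_v)\times_{\tN\times\tN}\tN \]
is a quasi-smooth derived scheme. Its points are the tuples $(g,\tau,B_0,\dots,B_k)$ with
\[(\tau,B_{j-1},B_j)\in S_{s_j}\quad(1\le j\le k),\qquad g\cdot\sigma(\tau,B_0)=(\tau^q,B_k).\]
Let $\pi_v:Y_v\to Z$ be the projection. By Theorem \ref{thmSpec} and base change, we have up to shift
\begin{equation}\label{eqE}
\cE_w\simeq\pi_{v*}\cO(\mu),
\end{equation}
where $\cO(\mu)$ is pulled back through $B_k$. In particular $Z(\hG)^\sigma$ acts on $\cE_w$ by $\mu$, that is, by $\kappa(b_w)$.

\section{Galleries}

The Newton strata are generated by objects $\Ch(\Delta_w)$, whereas \eqref{eqE} computes the objects $\Ch(\Theta_w)$. In this section we give two ways to pass from the former to the latter. We use the oriented galleries of Ram and G\"ortz \cite{Gor}.

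\subsection{Signed words}

A \emph{signed word} consists of simple affine reflections $s_1,\dots,s_k$, an element $\omega$ of length zero, and signs $\varepsilon_1,\dots,\varepsilon_k$. Its object is
\[\nabla_{s_1}^{\varepsilon_1}*\cdots*\nabla_{s_k}^{\varepsilon_k}*\nabla_\omega\in\cH .\]
The triangles $\mathbf 1\to\Delta_s\to\mathrm{IC}_s$ and $\mathrm{IC}_s\to\nabla_s\to\mathbf 1$ give the following rule.
\begin{equation}\label{eqFlip}
\parbox{0.85\textwidth}{Changing the sign $\varepsilon_j$ does not change the object, modulo the category generated by the object of the signed word with the $j$-th letter erased.}
\end{equation}

Given $x\in\tW$, a word defines the gallery $x\alc,\ xs_1\alc,\ xs_1s_2\alc,\dots$, and we say that it goes from $x$ to $x'=xs_1\cdots s_k\omega$. A step across a wall $\langle\alpha^\vee,\cdot\rangle=n$, with $\alpha>0$, is \emph{upward} if $\langle\alpha^\vee,\cdot\rangle$ increases. The \emph{natural signs} are $+1$ on the upward steps and $-1$ on the others.

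With the natural signs, the object of the word is
\[ J(x,x')=\nabla_{x^{-1}y}*\nabla_{x'^{-1}y}^{-1},\]
for any sufficiently dominant translation $y$. Indeed, a step is upward exactly when it moves towards $y\alc$. This proves the formula for a single letter, and the product telescopes. So $J(x,x')$ depends only on $x$ and $x'$. We have
\[ J(x,x')*J(x',x'')=J(x,x''),\qquad \sigma J(x,x')=J(\sigma x,\sigma x').\]
Since $\ell(vt_\mu)=\ell(v)+\ell(t_\mu)$ for dominant $\mu$, we also have $\Theta_w=J(w^{-1},1)$.

\begin{Lem}\label{lemTri}
For all $x,w\in\tW$, we have $J(x,xw)\in\langle\Delta_y:y\le w\rangle=\langle\Theta_y:y\le w\rangle$.
\end{Lem}

\begin{proof}
Take a reduced word for $w$. The object of a proper signed subword is supported on cells $y<w$. By \eqref{eqFlip}, $J(x,xw)$ is therefore isomorphic to $\Delta_w$ modulo $\langle\Delta_y:y<w\rangle$. This applies to $\Theta_w$, and we conclude by induction on $w$.
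\end{proof}

The next lemma is the argument by which Kottwitz and Rapoport \cite{KR} show that admissible alcoves are permissible.

\begin{Lem}\label{lemDisp}
Let $a\in\calc$ and $y\le w$. Then $y\sigma(a)-a\in\Conv\big(W(w\sigma(a)-a)\big)$.
\end{Lem}

\begin{proof}
We may assume that $y=rw$, where $r$ is the reflection in a wall separating $\alc$ from $w\alc$. Put $a'=w\sigma(a)$. Write $r(e)=e-f(e)\alpha$, where $f$ is an affine function with $f(a)\le0\le f(a')$. Then $r(a')-a=(a'-a)-f(a')\alpha$ lies on the segment from $a'-a$ to $s_\alpha(a'-a)=(a'-a)-(f(a')-f(a))\alpha$.
\end{proof}

\subsection{Reduction to a Levi subgroup}

Let $\hM$ be a $\sigma$-stable standard Levi subgroup, with Weyl group $W_M$, and put $\tW_M=\XX\rtimes W_M$. An \emph{$M$-wall} is a wall attached to a root of $\hM$. The group $W_M$ permutes the positive roots outside $\hM$. Hence $\tW_M$ preserves the upward direction across all the other walls.

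\begin{Lem}\label{lemConj}
Let $m\in\tW_M$, and let $x\in\tW$ be such that no $M$-wall separates $\alc$ from $x\alc$. Then $\Ch\big(J(m^{-1}x,\sigma x)\big)\simeq\Ch(\Theta_m)$.
\end{Lem}

\begin{proof}
A minimal gallery from $1$ to $x$ crosses no $M$-wall, so $J(m^{-1},m^{-1}x)=J(1,x)$. It follows that $J(m^{-1}x,\sigma x)=J(1,x)^{-1}*\Theta_m*\sigma J(1,x)$.
\end{proof}

The hypothesis of the following proposition is a form of the $P$-alcove condition of \cite{GHKR}. For cocentres of affine Hecke algebras, a statement of this type is proved in \cite{HN2}.

\begin{Pro}\label{proLevi}
Let $w\in\tW$. Let $\xi\in\XX_{\mathbb R}$ be fixed by the linear part of $w\sigma$, and assume that $\calc+\xi$ meets $w\calc$. Let $z\in W$ be the shortest element such that $z\xi$ is antidominant, and let $W_M$ be the stabilizer of $z\xi$. Then $z\xi$ is $\sigma$-invariant, and $\Ch(\Delta_w)$ lies in the category generated by the $\Ch(\Theta_{vt_\mu})$ such that
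\begin{enumerate}
\item $v\in W_M$;
\item $\langle\lambda,\mu\rangle=\langle\lambda,z\nu_w\rangle$ for every $\lambda\in\XX^\vee$ fixed by $\sigma$ and by $W_M$.
\end{enumerate}
\end{Pro}

\begin{proof}
We have $\sigma\xi\in W\xi$, so the antidominant element $z\xi$ is $\sigma$-invariant. Put $m=zw\sigma(z)^{-1}$. The linear part of $m\sigma$ fixes $z\xi$, hence $m\in\tW_M$.

Let $C$ be the coset of $m$ under the group generated by the reflections in the $M$-walls. Let $\lambda$ be as in (2). For $vt_\mu\in C$, the map $vt_\mu\sigma$ increases the function $\langle\lambda,\cdot\rangle$ by the constant $\langle\lambda,\mu\rangle$, and this constant is the same for all elements of $C$. Since $\nu_m=z\nu_w$, it equals $\langle\lambda,z\nu_w\rangle$. So the elements of $C$ satisfy (1) and (2).

Call a signed word \emph{good} if it goes from $m'^{-1}z$ to $\sigma z$ for some $m'\in C$, and has the natural sign at every step which does not cross an $M$-wall.

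We claim that a reduced word for $w$, with all signs $-1$, is good. Choose $a\in\calc$ with $a+\xi\in w\calc$. A minimal gallery from $z$ to $zw$ only crosses walls which weakly separate $za$ from $za+z\xi$. For a positive root $\alpha$ outside $\hM$ we have $\langle\alpha^\vee,z\xi\rangle<0$, so the corresponding walls are crossed downward. Applying $m^{-1}$, we get a gallery from $m^{-1}z$ to $\sigma z$ with the same property. This proves the claim. The object of this word is $\Delta_w$.

In a good word, erase a letter which crosses an $M$-wall. If we keep the end point $\sigma z$, the first part of the gallery is reflected in that wall. The new word is therefore good. By \eqref{eqFlip} and induction on the length, the object of every good word lies in $\langle J(m'^{-1}z,\sigma z):m'\in C\rangle$. Finally, $z$ is the shortest element of $W_Mz$, so no $M$-wall separates $\alc$ from $z\alc$. We conclude by Lemma \ref{lemConj}.
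\end{proof}

\section{Weights of coherent complexes}

This section takes place entirely on the side of parameters. We define the windows and prove the two estimates for the complexes $\cE_w$.

\subsection{Windows}

For a complex $K$ of representations of $\Gm$, let $\tp(K)$ be the largest weight in its cohomology, with $\tp(0)=-\infty$. For a virtual finite dimensional representation $E$, let $\ngt(E)$ be the sum of its negative weights, counted with multiplicity. It is additive in $E$.

\begin{Def}
For $\cF\in\Coh(X)$ and a cocharacter $\lambda$ of $\hG$, put
\[ h_\cF(\lambda)=\max_{z\in A^\lambda}\ \tp\big((i_*\cF)|_z\big),\]
where $z$ runs over the closed points fixed by $\lambda$, and $|_z$ is the derived fibre. For a dominant $\sigma$-invariant $\nu\in\XX_{\mathbb R}$, the \emph{window} $\cW(\nu)$ is the full subcategory of those $\cF$ such that
\[ h_\cF(\lambda)\le n_\lambda+\langle\lambda^+,\nu\rangle\qquad\text{for all }\lambda .\]
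\end{Def}

The right hand side is the support function of $\Pi(\nu)$, so this agrees with the definition in the introduction. A window is closed under shifts, cones and direct summands.

The number $h_\cF(\lambda)$ depends only on the conjugacy class of $\lambda$. If $\lambda$ fixes a point of $A$, it is conjugate to $\sigma\lambda$. It is therefore enough to consider the $\lambda\in\XX^\vee$ that are antidominant and $\sigma$-invariant.

\begin{Lem}\label{lemNak}
Let $R=\bigoplus_{j\le0}R_j$ be a graded $\Lambda$-algebra of finite type, and $K$ a perfect graded complex over $R$. Then $\tp(K)$ is the maximum of $\tp(K|_y)$ over the closed points $y$ of $\operatorname{Spec}R_0$.
\end{Lem}

\begin{proof}
Let $N=\tp(K)$. The complex $K$ has a free resolution with generators of weights at most $N$, so $K\otimes_RR_{<0}$ has weights less than $N$. Hence $\tp(K\otimes_RR_0)=N$. Each weight component of $K\otimes_RR_0$ is perfect over $R_0$, so it vanishes if and only if all its fibres do.
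\end{proof}

\begin{Lem}\label{lemBB}
Let $Y$ be a smooth projective variety with an action of $\Gm$, and $K$ an equivariant perfect complex on $Y$. Then
\[\tp R\Gamma(Y,K)\le\max_{y\in Y^{\Gm}}\big(\tp(K|_y)+\ngt(T_yY)\big).\]
\end{Lem}

\begin{proof}
The Bia\l ynicki-Birula decomposition filters $R\Gamma(Y,K)$ by the local cohomologies along the attracting varieties $Y_C$ of the components $C$ of $Y^{\Gm}$. Let $N$ be the normal bundle of $Y_C$. At $y\in C$, its weights are the negative weights of $T_yY$. The local cohomology along $Y_C$ has an exhaustive increasing filtration whose graded pieces are shifts of
\[ R\Gamma\big(Y_C,\ K\otimes(\operatorname{Sym}^jN^\vee)^\vee\otimes\det N\big),\qquad j\ge0 .\]
The map $Y_C\to C$ is affine, and its algebra of functions has weights at most $0$. We apply Lemma \ref{lemNak} over an affine cover of $C$.
\end{proof}

\subsection{The upper bound}

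\begin{Pro}\label{proUpper}
Let $w\in\tW$ and $a\in\calc$, and put $\eta=w\sigma(a)-a$. For every cocharacter $\lambda$ of $\hG$,
\[ h_{\cE_w}(\lambda)\le n_\lambda+\langle\lambda^+,\eta^+\rangle .\]
\end{Pro}

\begin{proof}
Write $w=vt_\mu$ and $v=s_1\cdots s_k$, and let $\alpha_j$ be the simple root of $s_j$. The map $e:Y_v\to A\times\cB^{k+1}$ is a quasi-smooth closed immersion. Let $N$ be its normal bundle. For $z\in A^\lambda$, formula \eqref{eqE} gives
\[(i_*\cE_w)|_z=R\Gamma(\cB^{k+1},K),\qquad K=(e_*\cO(\mu))|_{\{z\}\times\cB^{k+1}} .\]
We apply Lemma \ref{lemBB}. Only the fixed points $y=(g,\tau,B_0,\dots,B_k)$ which lie in $Y_v$ contribute. At such a point, the cohomology of $K|_y$ is $\cO(\mu)_y\otimes\bigwedge^\bullet N_y^\vee$.

The cocharacter $\lambda$ has values in each $B_j$. Its projection to the torus quotient of $B_j$ is an element $\lambda_j\in\XX^\vee$, which is $W$-conjugate to $\lambda^+$. It acts on the fibre of $\cO(\chi)$ at $B_j$ with weight $\langle\lambda_j,\chi\rangle$. Let $I$ be the set of $j\geq1$ such that $B_j=B_{j-1}$. Then
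\[\lambda_j=\lambda_{j-1}\ \ (j\in I),\qquad \lambda_j=s_j\lambda_{j-1}\ \ (j\notin I),\qquad \lambda_k=\sigma\lambda_0 .\]
The last equality holds because $B_k=g\sigma(B_0)$ and $\lambda=g\sigma(\lambda)g^{-1}$. Put $t_j=\langle\lambda_j,\alpha_j\rangle$. This is the weight of the tangent space at $B_j$ of the $s_j$-line.

\medskip

We first compute the contribution of the geometry. Let $T$ be the virtual tangent space of $Y_v$ at $y$. We have $N_y=T_zA+T\cB^{k+1}-T$ and $T_zA\simeq\hg\oplus\hg$. Thus
\[\tp(K|_y)+\ngt(T\cB^{k+1})=\langle\lambda_k,\mu\rangle+2n_\lambda+\ngt(T).\]
By the definition of $Y_v$,
\[ T=\hg+T_{(\tau,B_0)}\tN-T_{(\tau^q,B_k)}\tN+\sum_{j=1}^kT_j,\]
where $T_j$ is the virtual relative tangent space of the first projection $S_{s_j}\to\tN$. At a fixed point, the tangent space of $\tN$ has the same nonzero weights as $\hg$. So the first three terms contribute $-n_\lambda$ to $\ngt(T)$.

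The class $T_j$ is the tangent space of the $s_j$-line minus the fibre of $\cO(S_{s_j})$. This line bundle is the product of those of the two components of $S_{s_j}$. The diagonal component has weight $t_j$ if $j\in I$, and $0$ otherwise. The other component is the zero locus of an invariant section of $\cO(-\alpha_j)$ at $B_{j-1}$, so it has weight $-\langle\lambda_{j-1},\alpha_j\rangle$. The total weight is $0$ if $j\in I$, and $t_j$ otherwise. Hence $\ngt(T_j)=\min(0,t_j)$ for $j\in I$, and $T_j=0$ for $j\notin I$. We obtain
\begin{equation}\label{eqGeom}
\tp(K|_y)+\ngt(T\cB^{k+1})=n_\lambda+\langle\lambda_k,\mu\rangle+\sum_{j\in I}\min(0,t_j).
\end{equation}

\medskip

We now distribute $\mu$ along the chain. Put $a_j=s_j\cdots s_1(a)$, and
\[ c_j=\langle\alpha_j^\vee,a_{j-1}\rangle=\langle s_1\cdots s_{j-1}\alpha_j^\vee,a\rangle .\]
The expression for $v$ is reduced, so the coroot on the right is positive. Since $a\in\calc$, we get $0\le c_j\le1$.

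From $\eta=v(\sigma a+\mu)-a$ we deduce $\mu=v^{-1}\eta+a_k-\sigma a$. Using $\lambda_k=\sigma\lambda_0$, this gives
\[\langle\lambda_k,\mu\rangle=\langle\lambda_k,v^{-1}\eta\rangle+\sum_{j=1}^k\big(\langle\lambda_j,a_j\rangle-\langle\lambda_{j-1},a_{j-1}\rangle\big).\]
The $j$-th term of the sum is $-c_jt_j$ if $j\in I$, and $0$ otherwise. So \eqref{eqGeom} is equal to
\[ n_\lambda+\langle\lambda_k,v^{-1}\eta\rangle+\sum_{j\in I}\big(\min(0,t_j)-c_jt_j\big).\]
Each term of the last sum is at most $0$, because $0\le c_j\le1$. Finally $\langle\lambda_k,v^{-1}\eta\rangle\le\langle\lambda^+,\eta^+\rangle$.
\end{proof}

\subsection{The vanishing theorem}

Let $\lambda\in\XX^\vee$ be antidominant and $\sigma$-invariant. Let $\hM$ be its centralizer, and $\hP\supseteq\hB$ the parabolic subgroup on whose Lie algebra $\lambda$ has non-negative weights. Put $\mathbf P=\hP/\hP$ and $\mathbf M=\hM/\hM$. Then $\cL\mathbf P=Z_P/\hP$, where $Z_P$ is the derived fibre over $1$ of $c:A_P=\hP\times\hP\to\hP$. Likewise $\cL\mathbf M=Z_M/\hM$. We have maps
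\[\cL\mathbf M\xleftarrow{\ \mathsf q\ }\cL\mathbf P\xrightarrow{\ \mathsf p\ }\cL\mathbf G,\]
with $\mathsf q$ quasi-smooth and $\mathsf p$ proper. Put $\Eis=\mathsf p_*\mathsf q^*$.

The Levi subgroup of $G$ dual to $\hM$ is unramified and satisfies \eqref{star}. We mark the objects attached to it with the letter $M$.

\begin{Lem}\label{lemEis}
For $w\in\tW_M$, we have $\cE_w\simeq\Eis(\cE_w^M)$ up to shift.
\end{Lem}

\begin{proof}
We have $\mathbf U=\mathbf P\times_{\mathbf M}\mathbf U_M$, and $S_s/\hG=\mathbf P\times_{\mathbf M}S_s^M/\hM$ for $s\in W_M$. The same identity follows for $S_v$ when $v\in W_M$. Equalizers commute with fibre products, so
\[ Y_v/\hG=\cL\mathbf P\times_{\cL\mathbf M}Y_v^M/\hM .\]
The line bundle $\cO(\mu)$ is pulled back from the second factor. We conclude by \eqref{eqE} and base change.
\end{proof}

Since $\lambda$ acts trivially on $Z_M$, the category $\Coh(X_M)$ is graded by the weights of $\lambda$.

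\begin{Pro}\label{proVanish}
Let $\cF\in\Coh(X)$ and $d\in\mathbb Z$.
\begin{enumerate}
\item If $h_\cF(\lambda)<n_\lambda+d$, then $\RHom(\Eis\cE,\cF)=0$ for every $\cE\in\Coh(X_M)$ of weight $d$.
\item If $h_\cF(\lambda)=n_\lambda+d$, then $\RHom(\Eis(V\otimes\cO_{X_M}),\cF)\neq0$ for some finite dimensional representation $V$ of $\hM$ of weight $d$.
\end{enumerate}
\end{Pro}

\begin{proof}
Put $Z'=Z\times_AA_P$, and factor $\mathsf p$ as
\[ Z_P/\hP\xrightarrow{\ j\ }Z'/\hP\xrightarrow{\ f\ }Z/\hG .\]
The map $f$ is a base change of the proper map of smooth stacks $A_P/\hP\to A/\hG$. Hence $f^!\cF=f^*\cF\otimes\omega$, where $\omega$ is a shifted line bundle on $A_P/\hP$. At a point of $A^\lambda=\hM\times\hM$, its fibre is $\det(\hg/\hp)$, of weight $-n_\lambda$. Consider the bounded complex of $\hP$-modules
\[ Q=R\Gamma(Z',f^!\cF)=R\Gamma\big(A_P,(i_*\cF)|_{A_P}\otimes\omega\big).\]
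Lemma \ref{lemNak}, applied to $\cO(A_P)$, gives
\begin{equation}\label{eqQ}
\tp(Q)=h_\cF(\lambda)-n_\lambda .
\end{equation}

Let $V$ be a $\hP$-module with weights at least $d$, and $V'$ one with weights less than $d$. Then
\begin{equation}\label{eqExt}
\Ext^\bullet_{\hP}(V,V')=0 .
\end{equation}
Indeed, the functions on the unipotent radical of $\hP$ have weights at most $0$, so $V'$ has an injective resolution with weights less than $d$.

Let $\cC_d$ be the category of quasi-coherent complexes on $Z'/\hP$ generated under colimits and shifts by the $V\otimes\cO_{Z'}$, where $V$ has weights at least $d$. We have $\RHom(V\otimes\cO_{Z'},f^!\cF)=\RHom_{\hP}(V,Q)$. By \eqref{eqExt},
\begin{equation}\label{eqC}
\RHom(\cC_d,f^!\cF)=0\qquad\text{if }\tp(Q)<d .
\end{equation}

Next we resolve $j_*\cO_{Z_P}$. Put $D=\hP\times_{\hG}\{1\}$. Then $Z'=A_P\times_{\hP}D$ and $Z_P=Z'\times_D\{1\}$. The homology of $\cO(D)$ is the exterior algebra of $(\hg/\hp)^\vee$, so its augmentation ideal has positive weights. We pull back to $Z'$ the normalized bar resolution of $\Lambda$ over $\cO(D)$. This shows that the fibre of $\cO_{Z'}\to j_*\cO_{Z_P}$ lies in $\cC_1$.

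Let us prove (1). The bar resolution of $\cE$ over $\cO(Z_M)$ expresses it as a colimit of objects $V\otimes\cO_{Z_M}$, where $V$ is a bounded complex of $\hM$-modules of weight $d$. Hence $j_*\mathsf q^*\cE\in\cC_d$. By adjunction, $\RHom(\Eis\cE,\cF)=\RHom(j_*\mathsf q^*\cE,f^!\cF)$. This vanishes by \eqref{eqQ} and \eqref{eqC}.

Let us prove (2). Here $\tp(Q)=d$. Since $\cF$ is supported where $\tau$ is unipotent, we may replace $\cO_{X_M}$ by $\cO_{Z_M}$. By \eqref{eqC} for $d+1$,
\[\RHom(\Eis(V\otimes\cO),\cF)=\RHom_{\hP}(V,Q).\]
Let $m$ be the smallest degree in which $Q$ has cohomology of weight $d$. Let $V$ be a nonzero finite dimensional $\hM$-submodule of the weight $d$ part of $H^m(Q)$. As $d$ is the largest weight, the unipotent radical of $\hP$ fixes $V$. So $\Hom_{\hP}(V,H^m(Q))\neq0$. By \eqref{eqExt}, the cohomology of $Q$ in degrees less than $m$ does not contribute to $\RHom_{\hP}(V,Q)$. Therefore $H^m\RHom_{\hP}(V,Q)\neq0$.
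\end{proof}

The complex $\cE^M_{vt_\mu}$ has weight $\langle\lambda,\mu\rangle$. With Lemma \ref{lemEis}, we obtain the following.

\begin{Cor}\label{corVanish}
If $v\in W$ fixes $\lambda$ and $h_\cF(\lambda)<n_\lambda+\langle\lambda,\mu\rangle$, then $\RHom(\cE_{vt_\mu},\cF)=0$.
\end{Cor}

\section{Blocks and windows}

We now combine the two previous sections to prove the theorems of the introduction. Fix a dominant $\sigma$-invariant $\nu\in\XX_{\mathbb R}$. The set $Y=\{b:\nu_b\le\nu\}$ is finite and closed, and we write $\cS_{\le\nu}=\cS_Y$.

\subsection{Newton strata and weights}

\begin{Lem}\label{lemDom}
Let $\nu'$ be dominant and $\sigma$-invariant, with $\nu'\not\le\nu$. There is a dominant $\lambda\in\XX^\vee$, fixed by $\sigma$ and by the stabilizer of $\nu'$ in $W$, such that $\langle\lambda,\nu'\rangle>\langle\lambda,\nu\rangle$.
\end{Lem}

\begin{proof}
Suppose that there is no such $\lambda$. Taking $\lambda$ central, we see that $\nu-\nu'=\sum x_\alpha\alpha$ is a combination of simple roots. Its coefficients are $\sigma$-invariant. Let $\Delta'$ be the set of simple roots $\beta$ with $\langle\beta^\vee,\nu'\rangle=0$. Taking for $\lambda$ multiples of sums of fundamental coweights over $\sigma$-orbits, we get $x_\alpha\ge0$ for $\alpha\notin\Delta'$. For $\beta\in\Delta'$,
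\[\Big\langle\beta^\vee,\sum_{\alpha\in\Delta'}x_\alpha\alpha\Big\rangle=\langle\beta^\vee,\nu\rangle-\sum_{\alpha\notin\Delta'}x_\alpha\langle\beta^\vee,\alpha\rangle\ge0 .\]
The inverse of a Cartan matrix has non-negative entries, so $x_\alpha\ge0$ for $\alpha\in\Delta'$ as well. Thus $\nu'\le\nu$, a contradiction.
\end{proof}

\begin{Pro}\label{proKey}
Let $b\in B(G)$.
\begin{enumerate}
\item If $\nu_b\le\nu$, then $\LL(i_{b!}\cD_b)\subseteq\cW(\nu)$.
\item If $\nu_b\not\le\nu$, then $\RHom\big(\LL(i_{b!}\cD_b),\cW(\nu)\big)=0$.
\item The group $Z(\hG)^\sigma$ acts on $\LL(i_{b!}\cD_b)$ by $\kappa(b)$.
\end{enumerate}
\end{Pro}

\begin{proof}
By Corollary \ref{corCentred}, it is enough to consider $\LL\Ch(\Delta_w)$, where $b_w=b$ and $w\sigma(a)=a+\nu_w$ for some $a\in\calc$.

By Lemma \ref{lemTri}, this object lies in $\langle\cE_y:y\le w\rangle$. All these $y$ have the same Kottwitz point, which proves (3). By Lemma \ref{lemDisp} we have $(y\sigma(a)-a)^+\le\nu_b$. So Proposition \ref{proUpper} proves (1).

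For (2), we apply Proposition \ref{proLevi} with $\xi=\nu_w$. Then $z\nu_w=w_0\nu_b$. By Lemma \ref{lemDom}, there is an antidominant $\lambda$, fixed by $\sigma$ and $W_M$, such that
\[\langle\lambda,z\nu_w\rangle=\langle\lambda^+,\nu_b\rangle>\langle\lambda^+,\nu\rangle .\]
The object $\LL\Ch(\Delta_w)$ lies in the category generated by the $\cE_{vt_\mu}$ with $v\in W_M$ and $\langle\lambda,\mu\rangle=\langle\lambda,z\nu_w\rangle$. For $\cF\in\cW(\nu)$ we then have $h_\cF(\lambda)<n_\lambda+\langle\lambda,\mu\rangle$, and Corollary \ref{corVanish} applies.
\end{proof}

\subsection{The essential image}

\begin{The}\label{thmMain}
The functor $\LL$ restricts to an equivalence $\cS_{\le\nu}\xrightarrow{\sim}\cW(\nu)$.
\end{The}

\begin{proof}
By Proposition \ref{proKey}(1), $\LL$ sends $\cS_{\le\nu}$ into $\cW(\nu)$. Let $\cF\in\cW(\nu)$. Extend $\LL$ to a fully faithful functor $\Ind\cS\to\Ind\Coh(X)$, and let $M$ be the image of $\cF$ under its right adjoint.

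\medskip

\emph{The object $M$ lies in $\Ind\cS_{\le\nu}$.} Let $\cS'$ be generated by the $i_{b!}\cD_b$ with $b\notin Y$. Together, $\cS'$ and $\cS_{\le\nu}$ generate $\cS$. Since $Y$ is closed, $\RHom(\cS',\cS_{\le\nu})=0$. So $\Ind\cS_{\le\nu}$ is the right orthogonal of $\cS'$ in $\Ind\cS$. It contains $M$ by Proposition \ref{proKey}(2).

\medskip

\emph{The cone $N$ of $\LL M\to\cF$ is negligible.} It is right orthogonal to the image of $\LL$, hence to every $V\otimes\cO_X$. Now
\[ R\Gamma(Z,N)=\varinjlim_V\ \RHom(V^\vee\otimes\cO_X,N),\]
where $V$ runs over the finite dimensional subrepresentations of $\cO(\hG)$. Indeed this holds for coherent $N$, and both sides commute with filtered colimits. So $R\Gamma(Z,N)=0$. As $Z$ is affine, $N$ has zero cohomology.

\medskip

\emph{There is a triangle $M^-\to M\to M^+$ in $\Ind\cS_{\le\nu}$, with $\LL M^-$ negligible and $\LL M^+$ bounded below.} Since $\LL$ is fully faithful, an object of the first kind has no nonzero morphism to an object of the second kind. So the class of objects admitting such a triangle is closed under extensions.

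By Theorem \ref{thmAut}(1), $M$ is a finite extension of objects $i_{b*}M_b$, with $b\in Y$ and $M_b\in\Ind\cD_b$. We have $\RHom(i_{b!}\cD_b,i_{b'*}\cD_{b'})=0$ for $b\neq b'$. Hence
\[\Hom(P_b,H^jM_b)=\Hom(i_{b!}P_b,M[j])=\Hom(\LL i_{b!}P_b,\cF[j]).\]
The last group vanishes for $j\ll0$, because both complexes are bounded. So $\tau^{<-n}M_b$ is negligible for large $n$. By Proposition \ref{proStrata}, the functor $\LL i_{b*}$ has bounded amplitude. It therefore sends $\tau^{<-n}M_b$ to a negligible object, and $\tau^{\ge-n}M_b$ to an object that is bounded below. This gives the triangle for each $i_{b*}M_b$, and hence for $M$.

\medskip

We can now conclude. For large $n$, the truncation $\tau^{\ge-n}\LL M$ is isomorphic to $\cF$ by the second step, and to $\LL M^+$ by the third. Thus $\cF$ is a filtered colimit of objects of $\LL(\cS_{\le\nu})$. It is compact, so it is a direct summand of one of them. Since $\cS_{\le\nu}$ is idempotent complete, $\cF\in\LL(\cS_{\le\nu})$.
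\end{proof}

\begin{The}\label{thmBasic}
Let $b$ be basic. Then $\LL i_{b*}$ is an equivalence from $D^b(\cA_b^{\mathrm{fg}})$ onto the category of objects of $\cW(\nu_b)$ on which $Z(\hG)^\sigma$ acts by $\kappa(b)$.
\end{The}

\begin{proof}
As $\nu_b$ is central, the elements $b'$ with $\nu_{b'}\le\nu_b$ are the basic elements with Newton point $\nu_b$. They are distinguished by their Kottwitz points, and $\cS_{\le\nu_b}$ is the product of the categories $\cD_{b'}$. We conclude by Theorem \ref{thmMain} and Propositions \ref{proKey}(3) and \ref{proStrata}.
\end{proof}

\begin{Rem}
For $G$ semisimple and simply-connected, Lanard's decomposition \cite{Lan} becomes a product decomposition of $\cW(0)$. Each unipotent $\ell$-block, reduced modulo $\ell$, is thus derived equivalent to a direct factor of this window.
\end{Rem}

\subsection{Cuspidal representations}

Let $b$ be basic. We use the following standard fact (see \cite[\S6]{Dat}). A depth zero representation $V$ of $G_b(F)$ is cuspidal if and only if $V^{\cK^+}=0$ for every parahoric subgroup $\cK$ which is not maximal.

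In the situation of Theorem \ref{thmAut}(3), consider the points of $\calc$ that are fixed by $W_K$ and translated by $\nu_b$ under $\omega\sigma$. Modulo the centre, they form the closed facet of $\cK$ in the building of $G_b(F)$. So $\cK$ is not maximal if and only if they contain a segment of non-central direction.

\begin{The}\label{thmCusp}
Let $V\in D^b(\cA_b^{\mathrm{fg}})$ and $\cF=\LL i_{b*}V$. All the $H^j(V)$ are cuspidal if and only if
\[ h_\cF(\lambda)<n_\lambda+\langle\lambda^+,\nu_b\rangle\]
for every non-central cocharacter $\lambda$ of $\hG$.
\end{The}

\begin{proof}
Suppose that some $H^j(V)$ is not cuspidal. Write $b=b_\omega$ with $\omega$ of length zero. There is a standard non-maximal $\cK$ with $V^{\cK^+}\neq0$. The Deligne--Lusztig complexes generate the derived category of the unipotent blocks of $\cK/\cK^+$. So Theorem \ref{thmAut}(3) gives $w=u\omega$, with $u\in W_K$, such that $\RHom(\LL\Ch\Delta_w,\cF)\neq0$.

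The map $w\sigma$ translates by $\nu_b$ a segment $[a,a+\xi]\subseteq\calc$, with $\xi$ non-central. Then $\xi$ satisfies the hypotheses of Proposition \ref{proLevi}. Choose $\lambda$ antidominant and $\sigma$-invariant, with stabilizer the group $W_M$ of that proposition. It is non-central. We obtain $v\in W_M$ and $\mu$, with $\langle\lambda,\mu\rangle=\langle\lambda,\nu_b\rangle$, such that $\RHom(\cE_{vt_\mu},\cF)\neq0$. By Corollary \ref{corVanish}, the strict inequality fails for $\lambda$.

\medskip

Conversely, suppose that it fails for a non-central $\lambda$, which we take antidominant and $\sigma$-invariant. Let $\hM$ be its centralizer. Since $\cF\in\cW(\nu_b)$, we have $h_\cF(\lambda)=n_\lambda+\langle\lambda,\nu_b\rangle$. We apply Proposition \ref{proVanish}(2), and then Theorem \ref{thmSpec}(2) and Corollary \ref{corCentred} for $M$. This gives an element $w\in\tW_M$, centred for $M$, such that
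\begin{equation}\label{eqNonzero}
\langle\lambda,\nu_w\rangle=\langle\lambda,\nu_b\rangle,\qquad \RHom(\Eis\LL_M\Ch_M\Delta^M_w,\cF)\neq0 .
\end{equation}

We claim that $\nu_w=\nu_b$. Otherwise, let $\nu'\neq\nu_b$ be the $W_M$-conjugate of $\nu_w$ which is antidominant for $M$. Identify $\XX_{\mathbb Q}$ with $\XX^\vee_{\mathbb Q}$ by a positive definite form invariant under $W$ and $\sigma$. For large $n$, let $\lambda'\in\XX^\vee$ be a positive multiple of $n\lambda+\nu'-\nu_b$. It is antidominant, it is fixed by $\sigma$ and by the stabilizer of $\nu'$ in $W_M$, and $\langle\lambda',\nu'\rangle>\langle\lambda',\nu_b\rangle$. By Proposition \ref{proLevi} for $M$ and Lemma \ref{lemEis}, the complex $\Eis\LL_M\Ch_M\Delta^M_w$ lies in the category generated by the $\cE_{vt_\mu}$ such that $v$ fixes $\lambda'$ and $\langle\lambda',\mu\rangle=\langle\lambda',\nu'\rangle$. Corollary \ref{corVanish} then contradicts \eqref{eqNonzero}. This proves the claim.

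So $w\sigma(a)=a+\nu_b$ for a point $a$ of the closed fundamental alcove of $M$. By Lemmas \ref{lemTri} and \ref{lemDisp} for $M$, and Lemma \ref{lemEis}, there is $m\in\tW_M$ such that
\[ m\sigma(a)=a+\nu_b,\qquad \RHom(\cE_m,\cF)\neq0 .\]
Choose a non-central $\xi$ fixed by $\sigma$ and $W_M$. Then $m\sigma$ translates the line $a+\mathbb R\xi$ by $\nu_b$. This line lies in the closed fundamental alcove of $M$, which is a locally finite union of closed alcoves of $G$. One of them, say $x\calc$, contains a segment of the line. Let $I\subseteq\calc$ be the image of this segment under $x^{-1}$.

By Lemmas \ref{lemConj} and \ref{lemTri}, there is $y\le x^{-1}m\sigma(x)$ such that
\[\RHom(\Ch\Delta_y,i_{b*}V)\neq0 .\]
By Lemma \ref{lemDisp}, $y\sigma$ translates every point of $I$ by $\nu_b$. Write $y=u\omega$, with $u$ in the affine Weyl group and $\omega$ of length zero. As $\calc$ is a fundamental domain for the affine Weyl group, $\omega\sigma$ translates $I$ by $\nu_b$ and $u$ fixes $I$ pointwise. Let $K$ be the set of simple affine reflections fixing $I$ pointwise. It is stable under $\omega\sigma$, we have $u\in W_K$, and the corresponding parahoric subgroup $\cK$ is not maximal. Theorem \ref{thmAut}(3) now shows that $b_\omega=b$ and $V^{\cK^+}\neq0$. So some $H^j(V)$ is not cuspidal.
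\end{proof}

\section{Some examples}

To finish, we compute a few syzygies and compare the results with what is known about representations.

\subsection{The structure sheaf}

Locally, $Z$ is cut out in $A$ by equations with values in $\hg$. So the syzygies of $\cO_X$ at any point are $\bigwedge^\bullet\hg^\vee$, whose weights span the polytope $\Pi(0)$. Thus $\cO_X$ lies in $\cW(0)$ and reaches its boundary. This agrees with the fact that $\cO_X$ corresponds to the Gelfand--Graev representation.

\subsection{The group \texorpdfstring{$\mathrm{PGL}_2$}{PGL2}}

Here $\hG=\mathrm{SL}_2$, $\XX=\mathbb Z$ and $\Pi(0)=[-2,2]$. Even weights correspond to $\mathrm{PGL}_2(F)$, and odd weights to its anisotropic inner form.

\bigskip

Assume first that $q^2\neq1$ in $\Lambda$. Let $C\subset Z$ be the Steinberg component on which $g$ is conjugate to $\operatorname{diag}(q^{1/2},q^{-1/2})$. It is smooth of dimension $3$, and only the points with $\tau=1$ are fixed by a nontrivial torus. At such a point, the weights of the tangent space of $C$ are $2,2,-2$, and those of its conormal space in $A$ are $0,0,2$.

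The line bundle on $C$ with fibre of weight $m$ therefore has syzygies of weights $m$ and $m+2$. It lies in $\cW(0)$ exactly when $m\in\{-2,-1,0\}$. There are two even values, as many as the trivial and Steinberg representations of $\mathrm{PGL}_2(F)$. There is one odd value, matching the trivial representation of the inner form.

\bigskip

Assume now that $\Lambda=\Fl$, with $\ell$ odd and dividing $q+1$. Let $C\subset A$ be defined by
\[\operatorname{tr}g=0,\qquad\operatorname{tr}(g\tau)=0,\qquad\operatorname{tr}\tau=2 .\]
For $g=\operatorname{diag}(\sqrt{-1},-\sqrt{-1})$, these equations say that $\tau=\left(\begin{smallmatrix}1&x\\y&1\end{smallmatrix}\right)$ with $xy=0$. So $C$ has dimension $3$. On $C$ we have $g\tau g^{-1}=\tau^{-1}=\tau^q$, hence $C\subset Z$.

The three equations are invariant, so the Koszul resolution of $\cO_C$ has all its weights equal to $0$. By Theorems \ref{thmBasic} and \ref{thmCusp}, $\cO_C$ comes from a nonzero complex of cuspidal unipotent representations of $\mathrm{PGL}_2(F)$. There are no such representations in characteristic zero. Modulo $\ell$ they are known to exist when $\ell$ divides $q+1$, as constituents of the Steinberg representation, and we have recovered their existence from the equations of $Z$.

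\end{document}
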